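# Absence of tilted Dobrushin states in the 3D Ising model at low temperature

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the nearest neighbour Ising ferromagnet on $\mathbb Z^3$. We prove that, at low enough temperature, no Gibbs state has a rigid interface orthogonal to a direction with three nonzero components, such as $(1,1,1)$. Moreover, every Gibbs state that is periodic along such a plane is a mixture of the two pure phases. The temperature threshold is uniform on compact sets of directions. The proof represents the interface as a system of weakly interacting massless fermions. A convergent renormalization group analysis shows that its free energy is differentiable with respect to all local, position dependent perturbations, and this is incompatible with rigidity under any boundary condition.

## I. Introduction

Dobrushin [D] discovered that the three dimensional Ising model has low temperature Gibbs states in which the two pure phases coexist across a rigid interface, parallel to a coordinate plane. No such states exist in two dimensions [A, H]. The translation invariant states are mixtures of the two pure phases [B], and it is conjectured that Dobrushin's states are the only other extremal ones, see [C]. The basic test case is the interface orthogonal to $(1,1,1)$, whose instability is listed as an open problem in [BIV].

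The difficulty comes from the ground states. Those of a tilted interface are lozenge tilings, which have positive entropy and power law correlations [CK, KOS]. Thermal excitations are a *marginal* perturbation of the tiling measure, so contour methods cannot decide whether they pin the interface. For nearest neighbour height functions, Sheffield [S] excluded rigid states of irrational slope. Weak finite range perturbations of dimer models were shown to scale to the Gaussian free field in [GMT1, GMT2, GRT]. Laslier and Lubetzky extended this to a tilted solid-on-solid model with a potential [LL1], and recently to the tilted Ising interface on the torus [LL2], which is the result closest to ours. These theorems describe the limit of one family of measures, defined by periodic boundary conditions. They leave room for a second, rigid, state of the same slope, selected by other boundary conditions. As far as we know, this possibility has not been excluded.

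In this paper we exclude it. We prove a large deviation bound of surface order for all local observables of the interface. Such a bound survives a change of boundary conditions, and therefore constrains every Gibbs state. It only needs *upper* bounds on perturbed partition functions, so the multiscale integration can be stopped at the scale where the perturbation ceases to be small.

## II. The Model and the Main Results

### A. The model

The formal Hamiltonian is $-\sum_{\langle x,x'\rangle}\sigma_x\sigma_{x'}$, with $\sigma_x=\pm1$ and $x\in\mathbb Z^3$. A Gibbs state is a solution of the DLR equations at inverse temperature $\beta$. We call $\mu^\pm$ the plus and minus states, and $M^*=\mu^+(\sigma_0)$. Every Gibbs state is stochastically dominated by $\mu^+$, so one with magnetization $M^*$ at every site equals $\mu^+$.

Given a unit vector $\mathbf n$, we say that a Gibbs state $\mu$ is **flat with normal $\mathbf n$** if

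$$\mu(\sigma_x)\to\pm M^*\quad\text{as}\quad \mathbf n\cdot x\to\pm\infty .\tag{2.1}$$

No periodicity is required. Dobrushin's states are flat, with $\mathbf n$ a coordinate direction.

We regard sites as centres of unit cubes. A *surface* is a set of faces that is a cycle mod 2. Two sets of faces *touch* if they share a vertex, and connectedness is understood accordingly. The *contours* of $\sigma$ are the components of the surface separating opposite spins. We use two standard facts, valid for large $\beta$.

1. In any Gibbs state, a given finite connected surface with $k$ faces is a contour with probability at most $e^{-2\beta k}$ (Peierls).
2. There is a translation invariant function $\Phi$ of finite connected sets of faces with the following properties [KP]. For every vertex $v$,
$$\sum_{C\ni v}|\Phi(C)|e^{\beta|C|}\le1.\tag{2.2}$$
For every finite set of faces $\mathcal F$, the sum over families of non-touching connected surfaces in $\mathcal F$, with weight $e^{-2\beta}$ per face, equals $\exp\sum_{C\subset\mathcal F}\Phi(C)$.

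### B. The zero temperature case

By reflection we may assume $n_i>0$, and we set $\rho_i=n_i/(n_1+n_2+n_3)$. We call $(1,1,1)$ the vertical direction, $\pi$ the projection along it, and $x_1+x_2+x_3$ the *level* of $x$. Sites and cube vertices project onto a triangular lattice $\mathbb T$, with sides $\epsilon_i=\pi(e_i)$. The plane $\mathbf n^\perp$ is the graph of the linear level function $H_{\mathbf n}$ with $H_{\mathbf n}(\epsilon_i)=1-3\rho_i$.

A face orthogonal to $e_i$ projects onto a lozenge whose short diagonal is parallel to $\epsilon_i$. Monotone surfaces are thus lozenge tilings, i.e., dimer coverings of the honeycomb lattice dual to $\mathbb T$. A honeycomb edge has type $i$ if it crosses a side parallel to $\epsilon_i$. We label the black and white triangles by $\mathbb Z^2$, so that the black triangle $u$ is joined to the white triangles $u+(1,0)$, $u+(0,1)$, $u$ by edges of type 1, 2, 3. With edge weights $t_i$, the Kasteleyn operator has symbol

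$$K_t(k)=t_1e^{ik_1}+t_2e^{ik_2}+t_3 .$$

We write $K$ for $K_t$ at $t_i^0=\sin\pi\rho_i$. These are the sides of a triangle with angles $\pi\rho_i$. Hence $K$ has exactly two zeros $\pm p$, the *Fermi points*, and $2p\notin2\pi\mathbb Z^2$. For $\omega=\pm$, the linear form $D_\omega(q)=q\cdot\nabla K(\omega p)$ is a bijection from $\mathbb R^2$ to $\mathbb C$, and $D_-=-\overline{D_+}$.

### C. The positive temperature case

**Theorem 1.** *Let $\mathcal N$ be a compact set of unit vectors with $n_1n_2n_3\neq0$. There is $\beta_0$ such that, for $\beta\ge\beta_0$ and $\mathbf n\in\mathcal N$:*

*(a) no Gibbs state is flat with normal $\mathbf n$;*

*(b) every Gibbs state invariant under a rank two subgroup of $\mathbb Z^3\cap\mathbf n^\perp$ is a convex combination of $\mu^+$ and $\mu^-$.*

**Remarks.**

1) Part (a) covers rational and irrational directions, and assumes nothing on how the state is produced.

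2) We do not prove the full conjecture. Directions with a vanishing component are not treated, $\beta_0$ depends on $\mathcal N$, and we say nothing about states that are neither flat nor periodic.

3) The results of [GMT1, GMT2, GRT, LL1, LL2] are not used, but our strategy for the unperturbed flow is that of [GMT2]. The determinant bounds go back to [GK, Le], and we use them as in [GM]. Treating one step as a map on kernels with Gevrey cutoffs follows [GMR].

4) The marginal couplings are controlled by comparison with a solvable model, an idea of [BGM, BGPS]; see [BM] for a proof by Ward identities. We give a short argument suited to our setting.

In Sec. III A we define an interface model on the torus and state the main estimate, Theorem 2. In Sec. III B we represent the model as a Grassmann integral. Secs. III C and III D contain the ultraviolet and infrared integrations and the proof of Theorem 2. In Sec. III E we deduce Theorem 1(a). Appendix A constructs the fixed points, and Appendix B proves Theorem 1(b).

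## III. Renormalization Group Analysis

### A. Interfaces on the torus

Cut each face along the diagonal that projects onto the short diagonal of its lozenge. An *interface* $\Gamma$ is a surface with a finite odd number $N(T)$ of half-faces over every triangle $T$. It is the boundary of a function $s=\pm1$ of the cubes, equal to $+1$ far above and to $-1$ far below.

Let $u$ be a vertex of $T$, and let $a_1\le\dots\le a_N$ be the levels of the vertices over $u$ of these half-faces. We set

$$H(u)=a_1-a_2+\dots+a_N .$$

This is the level at which a single jump has the same integral as $s$ along the vertical through $u$, so it does not depend on $T$. For the honeycomb edge $e$ crossing the side $(u,u+\epsilon_i)$, put

$$f(e)=\tfrac13\,[1-H(u+\epsilon_i)+H(u)].$$

Then $f$ is an integer, $|f(e)|\le N(T)$, and the three values around each triangle add up to 1. Where $N=1$, $f$ is the dimer occupation number.

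The *state* of $T$ is the set of half-faces over $T$, modulo vertical translations. Two adjacent states *match* if their boundaries over the common side agree, modulo vertical translations. Since $H$ fixes the relative positions consistently, matching families of states are the same thing as interfaces modulo vertical translations. A *local* function is one that depends on finitely many states, and $\tau_u$ denotes translation.

A *torus configuration* is an $L$-periodic matching family. It is invariant under a lattice $\mathcal G$ projecting onto $L\mathbb T$, and we require $\Gamma/\mathcal G$ to be connected. The sum $W_i$ of $f$ across a closed line parallel to $\epsilon_i$ does not depend on the line. We write $W=(W_1,W_2)$; note that $W_3=L-W_1-W_2$.

For a connected set $X$ of vertices of $\mathbb T$, let $U_X(\Gamma)$ be the sum of $\Phi(C)$ over the sets $C$ that touch $\Gamma$ and whose vertices project onto $X$. We give a configuration the weight

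$$w_L(\Gamma)=\prod_i t_i^{LW_i}\,\exp\Big\{-\beta\sum_T(N(T)-1)-\sum_{\operatorname{diam}X<L/4}U_X(\Gamma)\Big\},\tag{3.1}$$

with sums over the torus. We call $Z_L$ the partition function and $\mathbb E_L$ the expectation.

The *star* of a vertex is the set of six triangles around it. A vertex is *singular* if its star contains a triangle with $N\ge3$. Join two triangles if they lie in the star of a singular vertex, or in the projection of a face of $\Gamma$. Each resulting class is either a single dimer or, together with its states, a *wall* $D$, of area $A(D)=\sum_{T\in D}N(T)$. We need three properties.

(W1) A side on the boundary of a class has $f=0$ and has $N=1$ on both sides. The two states there match automatically.

(W2) $A(D)\le C\sum_{T\in D}(N(T)-1)$.

(W3) $\Gamma/\mathcal G$ is connected if and only if its part over each wall is connected. There are at most $C^A$ walls of area $A$ containing a given triangle.

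The first two are immediate, and so is the "if" in (W3). Conversely, each component of the part of $\Gamma$ over $D$ has a number of half-faces of constant parity over the triangles of $D$. If $D$ has a triangle with $N=1$, exactly one component is odd. An even component lies over triangles with $N\ge3$, so every face touching it lies over $D$. It is then a component of $\Gamma/\mathcal G$, which is excluded. If $D$ has no triangle with $N=1$, it is the whole torus. Finally, a wall is determined by a connected lift of its faces and, if it winds around the torus, by the increments of $H$ along at most two cycles, each $O(A)$. This gives the count.

**Theorem 2.** *For $\beta\ge\beta_0$ and $\mathbf n\in\mathcal N$ there are $t_1,t_2,t_3>0$, a sequence $L\to\infty$ and a translation invariant probability measure $\nu$ such that:*

*(i) for all $M\ge1$, $\ \limsup L^{-2}\log\mathbb E_L\exp\sum_{D:\,A(D)\ge M}A(D)\le e^{-M}/100$;*

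*(ii) $\mathbb E_L\to\nu$ locally and, for every bounded local $F$ and all small $\alpha>0$,*

$$\limsup_L\ \sup_{|\alpha_u|\le\alpha}L^{-2}\log\mathbb E_L\exp\sum_u\alpha_u\big(\tau_uF-\nu(F)\big)\le C_F\,\alpha^{8/5};\tag{3.2}$$

*(iii) $\nu(f(e))=\rho_i$ for edges of type $i$.*

By Jensen's inequality, (i) implies that the states are tight, that $N(T)$ and $f(e)$ are uniformly integrable, and that singular vertices have $\nu$-density at most $1/100$.

### B. Grassmann integration

We attach a Grassmann variable $\bar\psi$ to each black triangle and a variable $\psi$ to each white one.

**Lemma 1.** *There is a sign $\varepsilon(W)$, depending only on $L$ and on $W$ mod 2, such that*

$$Z_{L,\theta}:=\sum_\Gamma w_L(\Gamma)\,\varepsilon(W)\,e^{i\theta\cdot W}=\int d\bar\psi\,d\psi\ e^{-\bar\psi K_t\psi+V_L},\tag{3.3}$$

*where the fields have boundary conditions twisted by $\theta$. Here $V_L$ is a sum of monomials indexed by connected "polymers" $D$, each with as many $\bar\psi$ as $\psi$. Their coefficients $c(D)$ satisfy, for every constant $C_1$,*

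$$\sum_{D\ni T}|c(D)|\,C_1^{A(D)}\to0\quad\text{as }\beta\to\infty,\tag{3.4}$$

*uniformly in $L$, $\theta$ and complex $t$ near $t^0$. For polymers of diameter less than $L/4$, $c(D)$ is independent of $L$ and $\theta$, and is real for real $t$.*

Expanding $\varepsilon$ in characters of $(\mathbb Z/2)^2$, we get for $t_i>0$

$$|Z_{L,\theta}|\le Z_L\le\sum_{\theta'\in\{0,\pi\}^2}|Z_{L,\theta'}|.\tag{3.5}$$

PROOF. The function $U_X$ depends only on the states in the stars of $X$. If $N_X$ is the number of vertices of $\Gamma$ over $X$, then (2.2) gives $|U_X|\le e^{-\beta|X|/4}N_X$. Hence

$$|e^{-U_X}-1|\le e^{-\beta|X|/8}\exp\big(2e^{-\beta|X|/8}N_X\big).\tag{3.6}$$

Expand $\prod_X(1+(e^{-U_X}-1))$, and call *marked* the sets selected in a given term. In forming the classes, join also all the triangles in the stars of a marked set. The classes other than unmarked dimers, with their states and marks, are the polymers. By (W1) and (W3), marked configurations correspond bijectively to tilings of the torus by polymers and dimers, and the weight factorizes.

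Consider a polymer of area $A$. Let $S$ be the sum of its excess $\sum(N-1)$ and of the sizes of its marked sets. Then $A\le CS$ by (W2), and its weight is at most $C^Ae^{-\beta S/8}$ by (3.6). Its support and states can be chosen in $C^A$ ways, and the sum of $e^{-\beta S/16}$ over the marks is at most $e^A$. This proves (3.4).

It remains to choose the signs. The set $\mathcal O$ of edges with $f$ odd has degree 1 or 3 at every honeycomb vertex $v$. Introduce anticommuting symbols $\chi_{v,e}$ of square 1, and let $q_e=\chi_{b,e}\chi_{w,e}$ for $e=(b,w)$. Let $\chi_v(\mathcal O)$ be the product, in counterclockwise order, of the symbols at $v$ of the edges in $\mathcal O$. This is well defined, since a cyclic permutation of three symbols is even. Define $\varepsilon(\mathcal O)$ by

$$\prod_{e\in\mathcal O}q_e=\varepsilon(\mathcal O)\prod_v\chi_v(\mathcal O),$$

with a fixed order of the vertices. Multiply this identity by the product of the $q_e$ around a hexagon, and let $j$ be the number of its edges in $\mathcal O$.

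- On the left, $\mathcal O$ is flipped along the hexagon, with a factor $(-1)^j$, because $q_e^2=-1$.
- On the right, up to a fixed sign, each of the six $\chi_v$ is multiplied by $\chi_{v,\rm in}\chi_{v,\rm out}$. Orient the hexagon so that (in, out, third edge) is counterclockwise. Checking the four cases, the result is the new $\chi_v$, with a minus sign exactly when the incoming edge is in $\mathcal O$. This also gives $(-1)^j$.

Thus a flip multiplies $\varepsilon$ by a constant. The constant is 1, because the rotation of three dimers is an even permutation. Hence $\varepsilon$ depends only on $W$ mod 2.

To a polymer $D$ we assign the monomial obtained from $\prod_{e\in\mathcal O\cap D}q_e$ by replacing each $\chi_v$ with $-\bar\psi_v$ or $\psi_v$. It has as many black as white variables, because $f$ is a flow from black to white that vanishes on the boundary of $D$. The Grassmann integral selects the tilings, with sign $\varepsilon$. Finally, give an edge of type $i=1,2$ the phase $e^{i\theta_if(e)/L}$. By conservation of the flow, these phases are absorbed into the boundary conditions for dimers and for polymers of diameter less than $L/4$. ∎

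### C. Free energy: The ultraviolet integration

*Norms.* A *potential* is a series of monomials in fields $\bar\psi_\omega(x),\psi_\omega(x)$, $x\in\mathbb R^2$, with equal numbers of $\bar\psi$ and $\psi$ and no constant term. Its kernels $V_{n,\underline\omega}$, of degree $2n$, are complex measures. We set

$$\|V\|_{r,\sigma}=\sum_{n,\underline\omega}r^{2n}\sup_{i,x'}\int_{|x_i-x'|\le1}e^{\sigma\sqrt{\operatorname{diam}\underline x}}\,|V_{n,\underline\omega}|(d\underline x).$$

Lattice potentials have atomic kernels. A potential invariant under the twisted periods of a torus is evaluated on that torus by restricting its first variable to a fundamental domain. "Gevrey" always means of order $3/2$, so that Fourier transforms decay like $e^{-c|x|^{2/3}}$.

**Lemma 2.** *Let $\hat g$ be Gevrey, and either compactly supported or periodic. Let $\kappa^2$ bound $(2\pi)^{-2}\int|\hat g|$ and its Riemann sums on the tori considered, and let $r\ge2\kappa+4$. Let $\tilde V$ be the non-constant part of $\log\int P_g(d\psi')e^{V(\psi+\psi')}$, where $P_g$ is the Gaussian integration with covariance $g$. For small $\|V\|_{r,1}$, $\tilde V$ is analytic in $V$, and its term of order $q$ obeys*

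$$\|\tilde V^{(q)}\|_{1,1}\le C_g^{\,q-1}\|V\|_{r,1}^q .$$

*On a torus of side $\ell$, the result is represented by a potential $\tilde V_\ell$ with the same bound, and $\|\tilde V_\ell-\tilde V\|_{1,1/2}\le C_N\ell^{-N}\|V\|_{r,1}$ for every $N$. The constant term is $O(\ell^2\|V\|_{r,1})$. It equals $\ell^2$ times its mean infinite volume density, up to $O(\ell^{-N}\|V\|_{r,1})$.*

PROOF. We use the Brydges–Battle–Federbush formula, see [GM]. A truncated expectation of $q$ monomials is a signed sum over sets of $q-1$ contractions joining them into a tree. Each term is the product of the tree propagators and of an average of determinants $\det[t_{ii'}g(x-x')]$ of the remaining fields, where $t_{ii'}$ are scalar products of unit vectors. By the Gram–Hadamard inequality, the determinant costs at most $\kappa$ per field.

Integrate from the leaves of the tree. The weight is submultiplicative, so each line costs a constant $C_g$. A monomial with $k$ fields and $d$ tree lines contributes at most $\frac{k!}{(k-d)!}(1+\kappa)^{k-d}\le d!\,(\kappa+2)^k$. There are $(q-2)!/\prod(d_i-1)!$ trees with degrees $d_i$. Summing, and dividing by $q!$, gives the bound.

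On the torus, unfold the periodized propagator $g_\ell$ on the tree lines. We get the same expression on the plane, with $g_\ell$ in the determinants only. Interpolate there linearly between $g$ and $g_\ell$, which preserves the Gram bound. The derivative singles out one entry, bounded by

$$|(g_\ell-g)(x)|\le C_N\ell^{-N}e^{\sqrt{|x|}/2}.$$

The spare half of the weight pays for the exponential, and the spare factor 2 in $r$ pays for the choice of the entry. The constant term is treated in the same way. ∎

*The first step.* Fix a radial Gevrey function $0\le\chi\le1$, equal to 1 for $|k|\le1/2$ and to 0 for $|k|\ge1$. Let $a>0$ be small. Put $t_i=t_i^0(1+b_i)$, with $b_3=0$ and $|b|/a$ less than a small constant; for now $b$ is complex. For $k=\omega p+q$ define

$$\hat g_\omega(q)=\frac{\chi(q/a)}{D_\omega(q)+\chi(q/a)\,[K_t(k)-D_\omega(q)]},\qquad \hat g^{\rm uv}=\frac1{K_t}-\sum_\omega\hat g_\omega .$$

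The function $\hat g^{\rm uv}$ vanishes for $|q|\le a/2$ and is Gevrey. Decompose the field as $\psi^{\rm uv}(u)+\sqrt a\sum_\omega e^{i\omega p\cdot u}\psi_\omega(au)$, with opposite phases for $\bar\psi$, and integrate $\psi^{\rm uv}$ by Lemma 2. Since $1/\hat g_\omega=D_\omega/\chi+(K_t-D_\omega)$, the second term can be moved into the potential. We obtain

$$Z_{L,\theta}=\det K_\theta\ e^{F_{\rm uv}}\int P_{\chi/D}(d\psi)\,e^{V_0+E_0}.\tag{3.7}$$

Here:

1. $\det K_\theta=\prod_kK(k)$, up to a fixed sign, with $k\in(\theta+2\pi\mathbb Z^2)/L$ modulo $2\pi$.
2. The fields $\psi_\omega$ live on a torus of side $\ell_0=aL$, with twists $\theta-\omega Lp$. We call $\theta$ *admissible* if both twists are at distance at least $c_1$ from $2\pi\mathbb Z^2$.
3. $F_{\rm uv}$ is the constant term of Lemma 2, plus the sum over $k$ of the logarithms of $(K_t/K)\,D_\omega/(D_\omega+\chi[K_t-D_\omega])$. The last ratio is omitted where $\chi=0$. These numbers are close to 1, so $F_{\rm uv}$ is continuous and periodic on admissible $\theta$, and $F_{\rm uv}/L^2$ converges uniformly.
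4. $E_0=O(L^{-\infty})$ collects the finite size corrections, including the polymers of diameter at least $L/4$.
5. $V_0=\sum_\omega\xi_\omega\int\bar\psi_\omega\psi_\omega+R_0$, with $\xi_\omega=-K_t(\omega p)/a$. The map $b/a\mapsto\xi$ is a linear bijection, $R_0$ is analytic in $\xi$, and
$$\|R_0\|_{r,1}\le Ca+C_a\,\varepsilon_\beta,\qquad\varepsilon_\beta\to0\ \text{ as }\beta\to\infty.\tag{3.8}$$

In (3.8), the first term comes from Taylor's formula for $K_t$, multiplied by a Gevrey cutoff equal to 1 on $|k|\le1$. The second comes from (3.4).

Since $2p\notin2\pi\mathbb Z^2$, we can choose $c_1$ so that the four twists in (3.5) are admissible for at least one of any two consecutive values of $L$. These values form the sequence in Theorem 2. Constants are chosen in the order $c_1,r,\gamma,a,\beta_0$, uniformly on $\mathcal N$.

### D. Free energy: The infrared integration

*The map.* Choose $r$ as in Lemma 2 for the function $4\chi/D_\omega$, on tori of side $\ell\ge1$ with admissible twists, and write $\|\cdot\|=\|\cdot\|_{r,1}$. A *state of the flow* is $v=(m,\xi,y)$, with $m=(\lambda,m_+,m_-)$, $\xi=(\xi_+,\xi_-)$ and $y=(z_+,z_-,R)$. It stands for the covariance and the potential

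$$\frac{\chi_{z_\omega}}{D_\omega},\quad \chi_z=\frac{(1+z)\chi}{1+z\chi};\qquad V(v)=V_{\rm loc}+R,$$

$$V_{\rm loc}=\int dx\Big[\lambda\,\bar\psi_+\bar\psi_-\psi_+\psi_-+\sum_\omega\bar\psi_\omega(\xi_\omega+m_\omega D_{-\omega})\psi_\omega\Big].$$

Derivatives are represented by kernels, by convolution with a function $\varphi$. Its Fourier transform is radial and Gevrey, equals 1 on $|k|\le1$ and vanishes for $|k|\ge2$. This convolution acts trivially on the fields.

We say that $v\in\mathcal S_a$ if $R$ is invariant under $\psi_\omega(x)\to e^{i\omega p\cdot u}\psi_\omega(x+au)$, $u\in\mathbb Z^2$, with opposite phases for $\bar\psi$. The initial state lies in $\mathcal S_a$. We write $Z_\ell(v,E)$ for the normalized Gaussian integral of $e^{V(v)+E}$ on the torus of side $\ell$. The potential $E$ is only required to be defined on that torus.

Given a large $\gamma$, we define $\mathcal R:\mathcal S_a\to\mathcal S_{a/\gamma}$, near $v=0$, in four steps.

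1) *Integration.* Apply Lemma 2 with $\hat g(k)=(\chi_z(k)-\chi(\gamma k))/D_\omega(k)$. Since $g(0)=0$, the term of $\tilde V$ linear in $V_{\rm loc}$ is $V_{\rm loc}$ itself.

2) *Rescaling.* Substitute $\psi(x)\to\gamma^{-1/2}\psi(x/\gamma)$. The remaining covariance becomes $\chi/D_\omega$. In $V_{\rm loc}$, $\xi$ is multiplied by $\gamma$ and $m$ is unchanged. A kernel of degree $2n$ gains a factor $C\gamma^{2-n}$, and the weight with $\sigma=1/2$ now dominates the one with $\sigma=1$.

3) *Localization.* Consider the rescaled $\tilde V-V_{\rm loc}$. In its quartic part, move all fields to the position of the first. In its quadratic part, expand the second field to first order around the position of the first. Then convolve each variable of these parts with $\varphi$. The derivatives fall on $\varphi$, so the two Taylor remainders gain factors $\gamma^{-1}$ and $\gamma^{-2}$. Together with the terms of degree at least six, they form the new $R$.

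The localized terms are products of fields at one point, integrated against measures that are periodic up to phases. For small $a$, only the zero Fourier mode of these measures survives the convolution. The quadratic terms with two different $\omega$ have no such mode, and by anticommutativity only one quartic monomial is nonzero. The localized terms therefore have the form of $V_{\rm loc}$, plus $-\sum_\omega z'_\omega\int\bar\psi_\omega D_\omega\psi_\omega$.

4) *Renormalization.* Absorb this last term into the Gaussian integration, and replace $\psi_\omega$ by $\psi_\omega/(1+z'_\omega)$. The covariance becomes $\chi_{z'_\omega}/D_\omega$. On a torus this produces the factor $\prod_{\omega,k}(1+z'_\omega\chi(k))$.

The map $\mathcal R$ is analytic on a ball whose radius depends on $\gamma$. Its linear part at zero is

$$m'=m+O(\|R\|),\qquad\xi'=\gamma\xi+O(\|R\|),\qquad y'=\mathsf Ay .\tag{3.9}$$

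In $\mathsf Ay$ we have $|z'|\le C\|R\|$ and $\|R'\|\le C\gamma^{-1}\|R\|$, with $C$ independent of $\gamma$. Using the norm $\|R\|+c|z|$ with $c$ small, and taking $\gamma$ large, we get $\|\mathsf A\|\le1/4$.

On a torus, we put into $E'$ the rescaled difference between the result of the integration for $V(v)+E$ and the infinite volume result for $V(v)$. No localization is performed on it. By Lemma 2, for $\ell\ge\gamma$ and small $v,E$,

$$Z_\ell(v,E)=e^{F}Z_{\ell/\gamma}(\mathcal Rv,E'),\tag{3.10}$$

$$\|E'\|\le\gamma^{5/4}\|E\|+C_N\ell^{-N}\|v\|,\qquad|F-\ell^2e(v)|\le C\ell^2\|E\|+C_N\ell^{-N}\|v\| .\tag{3.11}$$

Here $e(v)=O(\|v\|)$ is independent of $\ell$ and $\theta$, and we bounded $C\gamma$ by $\gamma^{5/4}$. Both $F$ and $E'$ are analytic in $(v,E)$, and continuous and periodic in $\theta$. The Gram–Hadamard inequality also gives

$$|Z_\ell(v,E)-1|\le\exp\{C\ell^2(\|v\|+\|E\|)\}-1.\tag{3.12}$$

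*The flow.* Let $\mathcal S_0$ be the space of states invariant under all translations, under separate phase rotations of the two fields, and under the parity $\psi(x)\to\psi(-x)$, $\bar\psi(x)\to-\bar\psi(-x)$. It is contained in every $\mathcal S_a$, it is preserved by $\mathcal R$, and $\xi=0$ on it. The next lemma is proved in Appendix A.

**Lemma 3.** *There is an analytic function $y^*(m)=O(|m|^2)$ such that, for all small $m$, $(m,0,y^*(m))$ is a fixed point of $\mathcal R$ in $\mathcal S_0$.*

In terms of $\eta=y-y^*(m)$, the map reads

$$m'=m+N_1,\qquad \xi'=\gamma\xi+N_2,\qquad \eta'=\mathsf A\eta+N_3.$$

By Lemma 3 and (3.9), the analytic functions $N_1,N_2$ are $O(\|\eta\|+\|v\||\xi|)$, and $N_3=O(\|v\|(\|\eta\|+|\xi|))$. Given small $m_0,y_0$, we look for a trajectory with

$$m_j=m_0+\sum_{i<j}N_1(v_i),\qquad \eta_j=\mathsf A^j\eta_0+\sum_{i<j}\mathsf A^{j-1-i}N_3(v_i),\qquad\xi_j=-\sum_{i\ge j}\gamma^{j-1-i}N_2(v_i).$$

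The right sides define a contraction of a small ball in the norm $\sup_j[|m_j|+2^j(|\xi_j|+C_2\|\eta_j\|)]$, if $C_2$ is large. We obtain an analytic function $\xi_0=\Xi(m_0,y_0)$, whose trajectory satisfies $\|v_j\|\le C(|m_0|+\|y_0\|)$ for all $j$.

By (3.8), the analytic map $\xi\mapsto\Xi(0,(0,R_0(\xi)))$ sends a fixed ball into a much smaller one. It therefore has a unique fixed point, which determines $b$. The whole construction commutes with complex conjugation combined with $\omega\to-\omega$. By uniqueness, $b$ is real. This fixes the weights $t_i>0$, and $\delta_0=\sup_j\|v_j\|$ is as small as we wish.

*The unperturbed partition function.* Let $\ell_j=\ell_0\gamma^{-j}$. By (3.11), $\|E_j\|\le C\delta_0\ell_j^{-2}$. We iterate (3.10) until $\ell_j<\gamma^2$. By (3.12), the last integral is then within $1/2$ of 1. Hence, for admissible $\theta$:

(F1) $\log|Z_{L,\theta}|=L^2\mathsf P+o(L^2)$ uniformly, with $\mathsf P$ independent of $\theta$. By (3.5), also $\log Z_L=L^2\mathsf P+o(L^2)$.

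(F2) $Z_{L,\theta}/\det K_\theta$ has a logarithm that is continuous and periodic in $\theta$.

*Perturbations.* Modify the weights, keeping them positive, so that the exponent in (3.3) changes by a potential $\mathcal E$ of small lattice norm $\alpha$. Constants may now depend on $a$. We keep the trajectory $v_j$, and put the whole perturbation into $E_j$. We stop at the last step $J$ for which $\alpha\gamma^{5J/4}$ is less than a small constant. This $J$ does not depend on $L$, and $\gamma^{-2J}\le C\alpha^{8/5}$.

Replace $\mathcal E$ by $\zeta\mathcal E$, with $\zeta$ complex. By (3.11), for large $L$ the constant $F_j$ produced at step $j$ is analytic and $O(\ell_j^2)$ on the disc $|\zeta|\le c\,\alpha^{-1}\gamma^{-5j/4}$. By Cauchy's estimate, its linear term $\Lambda_j(\mathcal E)$ is $O(L^2\alpha\gamma^{-3j/4})$, and its higher order terms at $\zeta=1$ are $O(L^2\alpha^2\gamma^{j/2})$. The same holds for the ultraviolet step, which we include in $j=0$. By (3.12), the integral left after $J$ steps has modulus at most $e^{C\ell_J^2}$. The omitted unperturbed constants add up to $O(\ell_J^2)+o(L^2)$. Using (3.5), we get

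$$\log Z_L(\mathcal E)\le\log Z_L+\max_{\theta\in\{0,\pi\}^2}\operatorname{Re}\sum_{j\le J}\Lambda_j(\mathcal E)+CL^2\alpha^{8/5}+o(L^2).\tag{3.13}$$

PROOF OF THEOREM 2. Multiply the weight of each wall of area $A\ge M$ by $e^A$. By (3.4), this is a perturbation of norm at most $\varepsilon_\beta e^{-M}$, so (3.13) gives (i).

For (ii), treat the factors $e^{\alpha_u\tau_uF}-1$ as further marks in Lemma 1. Then $\mathcal E=\sum_u\alpha_u\mathcal E_u+O(\alpha^2)$, where the $\mathcal E_u$ are translates of each other. By translation invariance, $\Lambda_j(\mathcal E_u)$ does not depend on $u$. It is bounded by $C_F\gamma^{-3j/4}$ and, by Lemma 2, it converges as $L\to\infty$ to a limit $\Lambda_j^F$ independent of $\theta$. The terms with $j>J$ in $\sum_j\Lambda_j^F$ add up to $O(\alpha^{3/5})$. Thus (3.13) gives (3.2), with $\operatorname{Re}\sum_j\Lambda^F_j$ in place of $\nu(F)$. Taking $\alpha_u=\pm\alpha$ and using Jensen's inequality, we see that $\mathbb E_LF$ converges to this number. By tightness, the limits define a probability measure $\nu$.

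For (iii) we use a winding argument, in the spirit of [O]. The same proof, applied to the change $t_1\to t_1e^\alpha$, gives

$$\log Z_L(t_1e^\alpha)\le\log Z_L+L^2(S\alpha+C|\alpha|^{8/5})+o(L^2)$$

for small real $\alpha$. By Jensen's inequality and uniform integrability, $S=\nu(f(e))$ for edges of type 1.

Fix $\theta_2$ away from $\pm Lp_2$, so that all values of $\theta_1$ are admissible. By (F2), $Z_{L,\theta}$ and $\det K_\theta$ have the same winding number $\mathsf w$ as $\theta_1$ goes around the circle. It equals the number of values of $k_2$ with $|t_2^0e^{ik_2}+t_3^0|<t_1^0$. This inequality means $|k_2-\pi|<\pi\rho_1$, so $\mathsf w=L\rho_1+O(1)$.

Now $Z_{L,\theta}$ is a Laurent series in $e^{i\theta_1}$. The average of $\log|Z_{L,\theta}|$ over the circle of radius $e^{L\alpha}$ is convex in $\alpha$, with slope $L\mathsf w$ at zero. It is at most $\log Z_L(t_1e^\alpha)$, and at $\alpha=0$ it equals $\log Z_L+o(L^2)$ by (F1). Therefore $\rho_1\alpha\le S\alpha+C|\alpha|^{8/5}$ for both signs of $\alpha$, and $S=\rho_1$. Type 2 is treated in the same way, and type 3 follows. ∎

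### E. The Gibbs states

Let $h=H-H_{\mathbf n}$ and $P_n=\{u_1\epsilon_1+u_2\epsilon_2:0\le u_i<n\}$. Let $F_{n,M}$ be the fraction of pairs $u,u'\in P_n$ with $|h(u)-h(u')|\le M$. It is a bounded local function.

**Lemma 4.** *As $n\to\infty$, $\nu(|h(n\epsilon_i)-h(0)|)=o(n)$, and $\nu(F_{n,M})\to0$ for every $M>0$.*

PROOF. Let $F$ be bounded and local, and let $|c_u|\le1$ be real. Put

$$G_n=n^{-2}\sum_{u\in P_n}c_u(\tau_uF-\nu(F)).$$

Pack the torus with translates of $P_n$, and apply (3.2) with every choice of one sign per block. Jensen's inequality gives

$$\nu(|G_n|)\le C_F\,\alpha^{3/5}+\frac{\log2}{\alpha n^2}.$$

Hence $G_n\to0$ in $L^1(\nu)$. Take for $c_u$ the real and imaginary parts of $e^{ik\cdot u}$, and approximate integrable functions by local ones. We conclude that $\nu$ is ergodic, and that the translations have no eigenvalue other than 1.

By Theorem 2(iii), the increments of $h$ have mean zero. Averaging $h(u+n\epsilon_i)-h(u)$ over $u\in P_{\delta n}$ changes it by $O(\delta n)$ in $L^1$. The average is $o(n)$ by the mean ergodic theorem, which proves the first claim.

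The second claim is related to the height offset argument of [S]. Let $\Delta_u=h(u)-h(0)$. The operators

$$(\mathcal U_u\phi)(\Gamma,x)=\phi(\tau_u\Gamma,x-\Delta_u)$$

form a unitary representation on $L^2(\nu\times dx)$. If $\phi_0$ is the indicator of $|x|\le M$, its average over $P_n$ has squared norm at least $M\nu(F_{n,M})$. If this does not tend to zero, the mean ergodic theorem gives an invariant vector $\phi\ne0$. By ergodicity, $\phi(\Gamma,\cdot)\neq0$ almost surely.

The smallest median $x_0(\Gamma)$ of $|\phi(\Gamma,x)|^2dx$ satisfies $x_0(\tau_u\Gamma)=x_0(\Gamma)-\Delta_u$. But $\Delta_{\epsilon_i}=3(\rho_i-f)$, with $f$ an integer. Thus $e^{-2\pi ix_0/3}$ is an eigenfunction of $\tau_{\epsilon_i}$, with eigenvalue $e^{2\pi i\rho_i}\neq1$. This is a contradiction. ∎

We now transfer (3.2) to the spin system. For a site $x$, let $d(x)$ be its level minus $H_{\mathbf n}(\pi x)$; this is a positive multiple of $\mathbf n\cdot x$. Let

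$$Q=\{x:\pi x\in P_L,\ |d(x)|\le L\}.$$

Given $\delta>0$, the *collar* is the set of sites within distance $1/\delta$ of the boundary $\partial Q$, on either side.

For $s:Q\to\{\pm1\}$, let $\Gamma(s)$ be the set of faces between sites of $Q$ with opposite signs. We call $s$ *good* if it differs from $\operatorname{sign}d$ on at most $\delta L^2$ collar sites, and every component of $\Gamma(s)$ touches $\partial Q$. Define

$$w(s)=\exp\Big\{-2\beta|\Gamma(s)|-\sum_{C\text{ touching }\Gamma(s)}\Phi(C)\Big\},\qquad Y[g]=\sum_{s\text{ good}}w(s)\,g(s).$$

Extend $s$ by $\operatorname{sign}d$ to the prism over $P_L$. Then extend it periodically, using the lifts of $L\epsilon_1,L\epsilon_2$ closest to $\mathbf n^\perp$. We call $\hat\Gamma(s)$ the resulting interface.

Let $\mu$ be a Gibbs state, and let $\Lambda$ be a cube containing $Q$, with its boundary at distance at least $L$ from $Q$. A contour is *inner* if it lies in the interior of $\Lambda$. Flipping the interiors of all inner contours turns the spins into *labels*. Let $s$ be their restriction to $Q$. Let $\mathcal A$ be the event that the labels differ from $\operatorname{sign}d$ on at most $\delta L^2$ collar sites. On $\mathcal A$, $s$ is good.

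We write $X\lesssim X'$ if $X\le e^{o_\delta(1)L^2}X'$ for large $L$, where $o_\delta(1)\to0$ as $\delta\to0$.

**Lemma 5.** *Let $F$ be bounded and local, let $|\alpha|$ be small, and put $G=\alpha\sum_{u\in P_L}(\tau_uF-\nu(F))$. Then every Gibbs state satisfies*

$$\mu\big(1_{\mathcal A}\,e^{G(\hat\Gamma(s))}\big)\lesssim e^{C_F|\alpha|^{8/5}L^2}.$$

PROOF. We use two observations.

(G1) For good $s$, $\Gamma(s)$ has $O(\delta L^2)$ faces in the collar. By (2.2), the sets $C$ of size at least $1/(2\delta)$ that meet $\partial Q$ have total weight $O(\delta L^2)$. Suppose $\Gamma(s)$ is glued to faces outside $Q$ or on $\partial Q$, of which $O(\delta L^2)$ lie in the collar. Then the sum of $\Phi$ is additive, up to $O(\delta L^2)$.

(G2) The number of ways to choose $O(\delta L^2)$ vertices of $\partial Q$ is $\lesssim1$. Hence the families of $O(\delta L^2)$ connected sets of faces touching $\partial Q$, with weight $e^{-\beta}$ per face, have total weight $\lesssim1$.

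The restriction on $X$ in (3.1) is immaterial for surfaces with $O(L^3)$ faces, by (2.2). Put $\mathcal Z=e^{-2\beta L^2}Z_L\prod_it_i^{-\rho_iL^2}$.

*Step 1: $\mathcal Z\lesssim Y[1]$.* Lift a torus configuration so that $|H(0)|\le3$. By Lemma 4, local convergence, uniform integrability and the triangle inequality, $\mathbb E_L|h(u)|=o(L)$ uniformly on $P_L$. Likewise $\mathbb E_L|W_i-L\rho_i|=o(L)$. The states are tight, and $N(T)$ is uniformly integrable. So, with probability at least $1/2$:

- the restriction $s$ to $Q$ is good;
- $|W_i-L\rho_i|\le\delta L$;
- at most $\delta L^2$ faces of $\Gamma/\mathcal G$ are not in $\Gamma(s)$.

Each component of these remaining faces touches $\partial Q$, because $\Gamma/\mathcal G$ is connected. By (G2), given $s$ there are $\lesssim1$ such configurations. Their weights are compared with $w(s)$ by (G1).

*Step 2: $Y[e^G]\lesssim\mathcal Z\,\mathbb E_Le^G$.* For good $s$, one period of $\hat\Gamma(s)$ consists of $\Gamma(s)$ and of $O(\delta L^2)$ further faces. In the quotient it has a component $\Gamma'$ with an odd number of half-faces over each triangle. This is a torus configuration, with $W_i=L\rho_i+O(1)$.

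The union $B$ of the other components has $O(\delta L^2)$ components, each touching $\partial Q$. Removing $B$ changes the sum of $\Phi$, and $G$, by $O(|B|)$, while $B$ has weight $e^{-2\beta|B|}$. The pattern $s$ is determined by $B$, by $\Gamma'$ and by one of $O(L)$ vertical positions. The claim follows from (G1) and (G2).

*Step 3: $\mu(1_{\mathcal A}e^G)\lesssim Y[e^G]/Y[1]$.* Condition on the spins outside $\Lambda$, and call $Z_\Lambda$ the partition function. Let $s'$ range over the labels outside $Q$ that occur on $\mathcal A$, and let $s$ be good. Let $\Sigma$ be the boundary of $(s',s)$. Let $Z(s',s)$ be the weight of the spin configurations whose contours are the components of $\Sigma$, together with further inner contours. By the cluster expansion and (G1),

$$Z(s',s)=w'(s')\,w(s)\,e^{O(\delta L^2)}$$

for some function $w'$. The conditional expectation of $1_{\mathcal A}e^G$ is therefore $\lesssim Y[e^G]\sum_{s'}w'(s')/Z_\Lambda$.

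On the other hand, $\Sigma$ has $O(\delta L^2)$ inner components, and each of them touches $\partial Q$. By (G2), a given spin configuration contributes to $\lesssim1$ pairs $(s',s)$. Hence $Y[1]\sum_{s'}w'(s')\lesssim Z_\Lambda$.

The three steps and (3.2) prove the lemma. ∎

PROOF OF THEOREM 1(a). Suppose that $\mu$ is flat. By (2.1) and stochastic domination, its translates converge locally to $\mu^\pm$ as $d(x)\to\pm\infty$. By the Peierls bound, the label of $x\in Q$, or of a collar site, is determined by $\sigma_x$ and the contours of diameter less than $k$ around $x$, except with probability $O(e^{-k})$. Therefore

$$\lim_{M\to\infty}\ \limsup_L\ \sup_{|d(x)|\ge M}\mu\big(\text{label of }x\ne\operatorname{sign}d(x)\big)=0,\tag{3.14}$$

the supremum being over $Q$ and the collar. In particular, $\mu(\mathcal A)\to1$ for each $\delta$. Apply Markov's inequality to Lemma 5, choosing first $\alpha$ and then $\delta$. For every bounded local $F$ we get

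$$L^{-2}\sum_{u\in P_L}\tau_uF(\hat\Gamma(s))\to\nu(F)\quad\text{in }\mu\text{-probability}.\tag{3.15}$$

Thus the fraction of singular vertices is asymptotically at most $1/100$.

Choose $M$ so that the probability in (3.14) is at most $1/100$. Over a non-singular vertex $u$ the labels are monotone. If the sites over $u$ with $d\in[M,M+3)$ and with $-d\in[M,M+3)$ both have label $\operatorname{sign}d$, then $|h(u)|\le M+3$. The expected fraction of such $u$ is at least $0.9$.

Now $\tau_uF_{n,2M+6}$ is at least the square of the fraction of such vertices in $u+P_n$. By Jensen's inequality and (3.15), $\nu(F_{n,2M+6})\ge0.81$ for every $n$. This contradicts Lemma 4. ∎

## Appendix A: The fixed points

We prove Lemma 3. By (3.9) and the implicit function theorem in $\mathcal S_0$, the $y$-component of the fixed point equation has an analytic solution $y^*(m)=O(|m|^2)$. Let $B(m)=O(|m|^2)$ be the increment of $m$ under $\mathcal R$ at $(m,0,y^*(m))$. We must show that all Taylor coefficients of $B$ vanish, so it is enough to work with formal series.

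On $\mathcal S_0$ the two fields can be given independent nonzero twists $\theta=(\theta_+,\theta_-)$. For a finite list of twists, let $\Psi_\ell(v)$ be the vector of the differences between the corresponding values of $\log Z_\ell(v,0)$. By (3.12) and Cauchy's estimate, each Taylor coefficient of $\Psi_\ell$ is bounded by a power of $\ell$. By (3.10) and (3.11), coefficient by coefficient,

$$\Psi_\ell(v)=\Psi_{\ell/\gamma}(\mathcal Rv)+O(\ell^{-\infty}).\tag{A.1}$$

*The reference model.* Let $\zeta=(\zeta_0,\zeta_+,\zeta_-)$. Consider fermions on the torus of side $\ell$, without ultraviolet cutoff, with propagators $G_\omega=(D_\omega+\zeta_\omega D_{-\omega})^{-1}$ and interaction

$$\zeta_0\iint(\bar\psi_+\psi_+)(x)\,\mathsf v(x-x')\,(\bar\psi_-\psi_-)(x')\,dx\,dx'.$$

Here $\mathsf v$ is smooth, even and compactly supported, with integral 1. The logarithm of the partition function is the formal sum of the connected graphs made of fermion loops joined by $\mathsf v$-lines.

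The propagator has a simple pole in the complex coordinate determined by $D_\omega+\zeta_\omega D_{-\omega}$. Loops with three or more vertices are therefore absolutely integrable. A loop with two vertices is defined as a principal value, which exists because the double pole has zero angular average. A loop with one vertex is defined by the even part of $G_\omega$ at zero.

This model is solved by the cancellation of loops [DL].

- The symmetrized loop with $n\ge3$ vertices is an elliptic function of each vertex, with at most simple poles. The residues cancel between the two orders of the colliding vertices. It is thus a constant, equal by scaling to $c_n(\theta_\omega)\ell^{-n}$.
- The loop with two vertices is an even elliptic function, whose double pole does not depend on the twist. It equals $\Pi+c_2(\theta_\omega)\ell^{-2}$, with $\Pi$ of mean zero and independent of the twist.
- The loop with one vertex is $c_1(\theta_\omega)\ell^{-1}$.

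A graph vanishes if a $\mathsf v$-line joins a constant loop to a loop $\Pi$. Graphs made only of loops $\Pi$ do not depend on $\theta$. In a graph made only of constant loops, each line gives a factor $\ell^2$ and each vertex a factor $\ell^{-1}$. Hence the differences between twists are *exactly independent of $\ell$*.

Now split $\hat G_\omega$ into $\chi/(D_\omega+\chi\zeta_\omega D_{-\omega})$ and a remainder, and integrate the remainder. At each order in $\zeta$, its Fourier transform is $O(1/|x|)$ at the origin and decays like $e^{-c|x|^{2/3}}$. Each order thus consists of finitely many kernels of finite norm, with finite size corrections $O(\ell^{-\infty})$. Moving $\zeta_\omega D_{-\omega}$ into the potential, we obtain a formal series $v(\zeta)$ with coefficients in $\mathcal S_0$, and the factor $\prod_{\omega,k}(1+\chi\zeta_\omega D_{-\omega}/D_\omega)$.

At each order, the derivative in $\log\ell$ of the logarithm of this factor is a Riemann sum of a smooth compactly supported function. Its differences between twists therefore converge as $\ell\to\infty$, with error $O(\ell^{-\infty})$. Altogether,

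$$\Psi_\ell(v(\zeta))=\Psi(\zeta)+O(\ell^{-\infty})\tag{A.2}$$

for a formal series $\Psi$ independent of $\ell$.

The linear part $\Psi^{(1)}$ consists of differences of a function of the form

$$\pm\zeta_0\,c_1^+(\theta_+)\,c_1^-(\theta_-)+\zeta_+e_+(\theta_+)+\zeta_-e_-(\theta_-).$$

None of the four functions here is constant. Indeed, as $\theta\to0$, $c_1^\omega(\theta)-1/D_\omega(\theta)$ stays bounded, and $e_\omega(\theta)-D_{-\omega}(\theta)/D_\omega(\theta)$ has a limit. The expression is thus constant only if $\zeta=0$, and we can choose the list of twists so that $\Psi^{(1)}$ is injective.

*Conclusion.* Suppose that $B$ has a lowest nonzero homogeneous term $B_q$, with $q\ge2$. We work modulo terms of order $q+1$ in $\zeta$. Let $v_j=\mathcal R^jv(\zeta)$, with coordinates $m_j$ and $\eta_j=y_j-y^*(m_j)$. To this order,

$$m_{j+1}=m_j+B_q(m_j)+O(\eta_j),\qquad\eta_{j+1}=\mathsf A\eta_j+O(v_j)\,\eta_j .$$

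By induction on the order, the coefficients of $\eta_j$ decay exponentially in $j$, and those of $m_j$ grow at most linearly. The linear part of $m_j$ converges exponentially to a linear map $\mathsf T\zeta$.

Write $\simeq$ for equality up to $O(j^{-\infty})$ in each coefficient. Iterating (A.1) and using (A.2), with final torus of side $\ell=j$, gives

$$\Psi_j(v_j)\simeq\Psi(\zeta)\simeq\Psi_j(v_{j+1}).\tag{A.3}$$

Let $\mathsf L_j$ be the linear part of $m\mapsto\Psi_j(m,0,y^*(m))$. At first order, (A.3) says that $\mathsf L_j\mathsf T\simeq\Psi^{(1)}$. Hence $\mathsf T$ is invertible, and $\mathsf L_j$ converges to the injective map $\Psi^{(1)}\mathsf T^{-1}$. Since $m_{j+1}-m_j\simeq B_q(\mathsf T\zeta)$, subtracting the two sides of (A.3) gives $\mathsf L_jB_q(\mathsf T\zeta)\simeq0$. Therefore $B_q=0$, a contradiction. ∎

## Appendix B: The periodic states

We prove Theorem 1(b). Let $\mu$ be invariant under a rank two group $\mathcal G\subset\mathbf n^\perp$. By the Peierls bound, each site is almost surely surrounded by finitely many finite contours. Erasing all finite contours gives labels $s(x)$, whose boundary $\Gamma$ is the union of the infinite contours.

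Let $Q$ be a cube of side $n$ centred at the origin, and let $U=\{x\in Q:s(x)=-1\}$. Let $\mathsf M$ be the number of faces of $\Gamma$ between sites of $Q$, and let $\mathsf N$ be the number of sites of $U$ touching $\partial Q$. The boundary of $U$ consists of these $\mathsf M$ faces and of at most $C\mathsf N$ others. Each of its components touches $\partial Q$ at one of these $\mathsf N$ sites, because $\Gamma$ has no finite component. Flipping $U$, and counting the possible sets, we get

$$\mu(\mathsf M=k,\ \mathsf N\le k')\le\sum_{j\le Ck'}\binom{Cn^2}{j}\,C^{k+k'}e^{-2\beta(k-Ck')}.\tag{B.1}$$

With $k'=Cn^2$, this shows that $\mathsf M/n^2$ is uniformly integrable. By invariance, the expected number of faces of $\Gamma/\mathcal G$ is finite. The labels therefore have limits $s^\pm$ as $\mathbf n\cdot x\to\pm\infty$, in probability and along each column. These limits are invariant tail variables. Conditioning on them gives invariant Gibbs states, so we may assume that they are constant.

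Suppose that all labels in a ball of radius $k$ around $x$ are $+1$. A path of minus spins from $x$ to the boundary of the ball must then be enclosed by a finite contour of diameter at least $k$. This has probability $O(e^{-k})$. Condition on the minus clusters of the boundary of the ball. If they do not reach $x$, the Markov property and monotonicity give $\sigma_x$ a conditional mean of at least $M^*$. Hence

$$\mu(\sigma_x)\ge M^*-O(e^{-k})-2\mu(\text{some label in the ball is }-1),\tag{B.2}$$

and the same holds with the signs reversed.

If $s^+\ne s^-$, then (B.2) shows that $\mu$ is flat with normal $\pm\mathbf n$. This is excluded by part (a), applied to $\mathcal N\cup-\mathcal N$.

If $s^+=s^-=1$, then $\mu(\mathsf N)=o(n^2)$, and (B.1) gives $\mu(\mathsf M)=o(n^2)$. By invariance, $\Gamma$ is almost surely empty. Then (B.2) gives $\mu(\sigma_x)=M^*$ for all $x$, so $\mu=\mu^+$. In the remaining case, $\mu=\mu^-$. This completes the proof of Theorem 1. ∎
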